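\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\rk}{\mathrm{rk}}

\begin{document}

\title{\bf Holomorphic isometries from K\"ahler-Einstein manifolds to the complex projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a K\"ahler-Einstein metric which is locally induced by a holomorphic map to a finite dimensional complex projective space has positive Einstein constant. Consequently, every germ of Einstein complex submanifold of $\PP^N$ is a piece of a smooth Fano variety.
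\end{abstract}

\section{Introduction}

This paper determines the sign of the Einstein constant of a K\"ahler-Einstein submanifold of the complex projective space. The study of holomorphic isometries into complex space forms begins with Calabi \cite{C}. When the target is the Euclidean space or the unit ball, Umehara \cite{Um} showed that every Einstein complex submanifold is totally geodesic. The projective space has many more such submanifolds, since every flag manifold occurs. They were classified by Smyth \cite{Sm} and Chern \cite{Ch} in codimension one and by Tsukada \cite{Ts} in codimension two. In arbitrary codimension, Hulin proved that a germ of Einstein submanifold of $\PP^N$ extends to a complete one \cite{H1}, and that the Einstein constant of a {\em compact} one is positive \cite{H2}.

A conjecture of Loi and Zedda \cite{LZ} predicts that a complete Einstein submanifold of $\PP^N$ is homogeneous. It consists of two problems: to show that the submanifold is compact, and to classify the compact ones. The second has seen rapid progress. See \cite{CL} for surfaces, \cite{Hu} for toric manifolds and \cite{T3} for threefolds. The first amounts to showing that Hulin's positivity theorem holds without compactness. Ricci-flat metrics are excluded by the work of Arezzo, Li and Loi \cite{ALL}, and Salis \cite{Sa} recently proved positivity in the presence of a local symmetry. To our knowledge, negative Einstein constants had not been excluded in general in any dimension $n\geq 2$. We solve the first problem in all dimensions and codimensions.

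\medskip

Equip $\PP^N$ with the Fubini-Study metric $\omega_{\PP^N}=\sqrt{-1}\partial\bar\partial\log|Z|^2$. Throughout the paper $N$ is finite. A holomorphic map $F:(M,\omega)\to\PP^N$ is called an isometry if $F^*\omega_{\PP^N}=\omega$.

\begin{theorem}\label{main}
Let $(M,\omega)$ be a connected K\"ahler manifold of dimension $n\geq1$ with $\mathrm{Ric}(\omega)=\lambda\omega$, $\lambda\in\mathbb{R}$.
\begin{enumerate}
\item (Local version) If a nonempty open subset of $M$ admits a holomorphic isometry into $\PP^N$, then $\lambda>0$.
\item (Global version) The image of any holomorphic isometry $F:M\to\PP^N$ is an open subset of a smooth Fano variety $X\subset\PP^N$ whose induced metric is Einstein. If $M$ is complete, then $F$ is an isomorphism onto $X$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The theorem fails for the infinite dimensional projective space. See Example \ref{infinite}.
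\item Since $\omega$ may be rescaled, no constant multiple of a K\"ahler-Einstein metric with $\lambda\leq 0$ is induced from $\PP^N$ on any open set. This applies, for instance, to the Cheng-Yau metrics of pseudoconvex domains.
\item We make no claim about the compact case of the Loi-Zedda conjecture beyond what is known.
\end{enumerate}
\end{remark}

Our first step resembles the method by which Xiao and Yuan \cite{XY} study maps from the ball to Type IV domains. They regard the metric as induced from a space form, so that the isometry equation becomes an identity between finite sums of squares. A lemma of D'Angelo then turns this identity into an algebraic system for the map. We apply the same lemma to the Einstein equation. The resulting system expresses the tangent space of the submanifold as an algebraic function of the point. This use of the Gauss map goes back to Hulin \cite{H1}. The submanifold is therefore a leaf of an algebraic foliation without singularities, and Theorem \ref{main} reduces to the following statement, in which no curvature condition appears.

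\begin{theorem}\label{fol}
Let $Y\subset\PP^N$ be a smooth irreducible projective variety. Let $\F$ be a nonsingular holomorphic foliation of rank $n\geq 1$ on $Y$, all of whose leaves are Zariski dense. Then there are local parametrizations of two leaves, with holomorphic lifts $f,h$ to $\C^{N+1}\setminus\{0\}$, such that the meromorphic function of $(w,\bar z)$
\begin{equation}\label{hess}
\det\left(\frac{\partial^2}{\partial w_i\,\partial\bar z_j}\log\sum_{l=0}^N f_l(w)\overline{h_l(z)}\right)_{1\leq i,j\leq n}
\end{equation}
is not locally bounded.
\end{theorem}

When $Y$ is a single leaf, this is Hulin's argument in \cite{H2}: for fixed $z$, (\ref{hess}) is the Jacobian of a dominant rational map to $\C^n$, and $\C^n$ has infinite volume. One cannot integrate over the leaves of a general foliation (see Example \ref{susp}). We replace $\F$ by an auxiliary foliation over which one can integrate, and return to $\F$ by a transversality principle in the spirit of Ax \cite{Ax}. That principle holds only at general points of $Y$. A symplectic argument shows that the points at which we need it are general.

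By Theorem \ref{main}, each classification of compact Einstein submanifolds of $\PP^N$ is also a classification of germs. In particular we have the following.

\begin{corollary}\label{cor}
In every dimension, the Loi-Zedda conjecture is equivalent to its compact case. It holds in dimension two, even locally: every connected Einstein complex surface in $\PP^N$ is an open subset of a compact homogeneous one.
\end{corollary}

\section{Preliminaries and Some Examples}

We first recall two results on holomorphic isometries.

\begin{lemma}[Calabi \cite{C}, D'Angelo \cite{D}]\label{dangelo}
Let $A,B$ be holomorphic maps from a connected complex manifold to finite dimensional Hermitian spaces, with $|A|^2\equiv|B|^2$. Then $B=\mathbf{U}A$ for a linear isometry $\mathbf{U}$ defined on the span of the image of $A$.
\end{lemma}

\begin{theorem}[Hulin \cite{H1}]\label{hulin}
A germ of complex submanifold of $\PP^N$ whose induced metric is Einstein has rational Einstein constant. It extends to a complete K\"ahler-Einstein manifold, holomorphically and isometrically immersed in $\PP^N$.
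\end{theorem}

All fields below contain $\C$ and have finite transcendence degree over it, and all derivations are $\C$-linear. For fields $k\subset L$, write $\Der(L/k)$ for the $L$-space of derivations of $L$ that vanish on $k$, and put $\Der(L)=\Der(L/\C)$. Write $\Omega_k$ for the space of differentials of $k$ over $\C$. The annihilator of $\Der(L/k)$ in $\Omega_L$ is $L\Omega_k$. The {\em field of constants} of a set of derivations is their common kernel. It is algebraically closed if $L$ is.

The next lemma is a standard descent argument (cf. \cite{Ax}).

\begin{lemma}\label{descent}
Let $k$ be the field of constants of $\mathcal{P}\subset\Der(L)$. An $L$-subspace of $L\Omega_k$ that is stable under Lie derivatives along $\mathcal P$ has a basis in $\Omega_k$.
\end{lemma}

\begin{proof}
Write forms in the basis $dx_i$, where $(x_i)$ is a transcendence basis of $k$. A Lie derivative along $\mathcal P$ acts on the coefficients only. Applied to a vector of the reduced echelon basis of the subspace, it gives an element of the subspace whose pivot coefficients all vanish. This element is zero, so the coefficients of the echelon basis lie in $k$.
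\end{proof}

We shall use the rational quotient of Campana \cite{Ca} (see also \cite[IV.4]{K}) in the following form. Let $\sigma_j:V\to B_j$, $1\leq j\leq l$, be smooth surjective morphisms with irreducible fibers, where $V$ is a smooth irreducible variety. Let $\sigma:V\dashrightarrow B$ be given by $\C(B)=\bigcap_j\C(B_j)$. A {\em chain} of length $d$ is a sequence $(y_0,\dots,y_d)$ with $\sigma_i(y_{i-1})=\sigma_i(y_i)$ for all $i$, the index of $\sigma_i$ being read modulo $l$. The chains of length $d$ form an irreducible variety.

\begin{lemma}\label{chain}
\begin{itemize}
\item[(i)] For large $d$ and general $y_0$, the endpoints of the chains of length $d$ that start at $y_0$ are Zariski dense in the fiber of $\sigma$ through $y_0$.
\item[(ii)] Let $k_1,k_2\subset L$ be algebraically closed fields. An involutive subspace of $\Der(L)$ that contains $\Der(L/k_1)$ and $\Der(L/k_2)$ contains $\Der(L/k_1\cap k_2)$.
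\end{itemize}
\end{lemma}

\begin{proof}
The closures of the sets of endpoints are irreducible and increase with $d$. They stabilize to a subvariety $W(y_0)$ of the closure of the fiber of $\sigma$. For general $y$ and general $y'$ in the same fiber of some $\sigma_j$, we have $W(y')=W(y)$. The rational map $y\mapsto W(y)$ to the Chow variety of a compactification of $V$ therefore factors through $\sigma$. As $y\in W(y)$, this proves (i).

For (ii), choose a variety $V$ on which the two fields give such morphisms and the involutive subspace gives a nonsingular foliation. Each chain lies in one leaf. By (i), the general fiber of $\sigma$ is tangent to the foliation.
\end{proof}

We also need a uniform bound from real algebraic geometry. Two points in the same connected component of a semialgebraic subset of the unit ball can be joined, inside that subset, by a path whose length is bounded in terms of the ambient dimension and the number and degrees of the defining polynomials \cite[Chapter 4]{YC}. We use only the following special case.

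\begin{lemma}\label{paths}
Let $V$ be a Zariski open subset of a smooth projective variety with a Hermitian metric, and let $\sigma:V\to B$ be a morphism with connected fibers. There is $C>0$ such that any two points of a fiber are joined in that fiber by a path of length at most $C$.
\end{lemma}

We end this section with two examples.

\begin{example}\label{infinite}
The functions $e^{|z|^2}$ on $\C^n$ and $(1-|z|^2)^{-1}$ on $\mathbb{B}^n$ are infinite sums of squared moduli of monomials. Thus the flat metric and the complex hyperbolic metric are induced from $\PP^\infty$ (see \cite{C}). The finiteness of $N$ is essential in Theorem \ref{main}.
\end{example}

\begin{example}\label{susp}
Let $\Delta/\Gamma$ be a compact Riemann surface of genus at least two and let $Y=(\Delta\times\PP^1)/\Gamma$, foliated by the images of the discs $\Delta\times\{x\}$. Since $\Gamma$ has no finite orbit in $\PP^1$, all leaves are Zariski dense. Since $\Gamma$ preserves no probability measure on $\PP^1$, the foliation has no invariant transverse measure. So Theorem \ref{fol} cannot be proved by averaging Hulin's argument over the leaves.
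\end{example}

\section{On K\"ahler-Einstein submanifolds of $\PP^N$}

In this section we deduce Theorem \ref{main} and Corollary \ref{cor} from Theorem \ref{fol}. Write $\langle\cdot,\cdot\rangle$ for the standard Hermitian product on $\C^{N+1}$ and on its exterior and tensor powers. For a holomorphic lift $f$ of an $n$-dimensional submanifold of $\PP^N$, put
$$p_f=f\wedge\partial_1f\wedge\cdots\wedge\partial_nf.$$
For two such lifts $f,h$, expansion of the bordered determinant gives
\begin{equation}\label{border}
\langle p_f(w),p_h(z)\rangle=\langle f(w),h(z)\rangle^{n+1}\det\left(\frac{\partial^2}{\partial w_i\,\partial\bar z_j}\log\langle f(w),h(z)\rangle\right).
\end{equation}

\begin{proposition}\label{gauss}
Let $M\subset\PP^N$ be a small connected piece of an $n$-dimensional Einstein submanifold with Einstein constant $\lambda$. Let $Y_0$ be its Zariski closure and put $c=n+1-\lambda$. Then $TM$ extends to an algebraic subbundle $\F$ of $T\PP^N|_{Y_0}$ whose local sections are derivations of $\mathcal{O}_{Y_0}$ and are closed under the Lie bracket. Moreover, let $p(x)$ be a unit Pl\"ucker vector of the projective $n$-plane through $[x]$ tangent to $\F$. Then
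\begin{equation}\label{polar}
|\langle p(x),p(y)\rangle|=|\langle x,y\rangle|^{c}
\end{equation}
for all unit vectors $x,y$ over $Y_0$.
\end{proposition}

\begin{proof}
Let $f$ be a lift of $M$. By (\ref{border}) on the diagonal, the Einstein equation says that $\log|p_f|^2-c\log|f|^2$ is pluriharmonic. Thus $|\psi p_f|^2=|f|^{2c}$ for a nowhere vanishing holomorphic function $\psi$. Since $\log|p_f|^2$ is plurisubharmonic, $c\geq0$. If $c=0$, then $[p_f]$ is constant, $M$ is linear and the statement is clear. Otherwise, by Theorem \ref{hulin}, $c=a/b$ with positive integers $a,b$, and
$$|(\psi p_f)^{\otimes b}|^2=|f^{\otimes a}|^2.$$
Lemma \ref{dangelo} gives a linear isometry $\mathbf U$ with $\mathbf{U}f^{\otimes a}=(\psi p_f)^{\otimes b}$.

Let $x$ be a unit vector over $Y_0$. Then $x^{\otimes a}$ lies in the domain of $\mathbf U$, and $\mathbf{U}x^{\otimes a}=p(x)^{\otimes b}$ for a decomposable $(n+1)$-vector $p(x)$ with $x\wedge p(x)=0$. Indeed, these are Zariski closed conditions that hold on $M$. Since $\mathbf U$ is an isometry, $|p(x)|=1$ and (\ref{polar}) holds. So $[x]\mapsto[p(x)]$ is a morphism from $Y_0$ to the Grassmannian that extends the Gauss map, and it defines $\F$. Its local sections annihilate the differentials of the equations of $Y_0$ and are closed under the bracket, because this is so along the Zariski dense set $M$.
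\end{proof}

{\bf Proof of Theorem \ref{main} assuming Theorem \ref{fol}.} Let $Y_0$ and $\F$ be as in Proposition \ref{gauss}. Call a Zariski closed subset of $Y_0$ invariant if the local sections of $\F$ preserve its ideal. Their local flows then act on it by automorphisms, so its irreducible components and its singular locus are invariant too (cf. \cite{Se}). Let $Y$ be a minimal nonempty invariant subset. Then $Y$ is smooth and irreducible, and $\F$ restricts to a nonsingular foliation of rank $n$ on $Y$. The Zariski closure of a leaf is invariant, so all leaves are Zariski dense in $Y$.

By (\ref{border}) and (\ref{polar}), for any two leaves of $Y$ the modulus of (\ref{hess}) equals
$$\frac{|p_f(w)|\,|p_h(z)|}{|f(w)|^c\,|h(z)|^c}\;|\langle f(w),h(z)\rangle|^{-\lambda}.$$
This is locally bounded if $\lambda\leq0$. Theorem \ref{fol} therefore gives $\lambda>0$.

For the global version, extend a germ of $F(M)$ to a complete manifold by Theorem \ref{hulin}. It is compact by Myers' theorem. Its image is algebraic, so $\dim Y_0=n$, and $F(M)\subset Y_0$ by analytic continuation. As $\dim Y\geq n$, we get $Y_0=Y$. Hence $X=Y_0$ is smooth. Its induced metric is real analytic, so it is Einstein with constant $\lambda>0$, and $X$ is Fano. If $M$ is complete, the local isometry $F:M\to X$ is a covering. It is an isomorphism because Fano manifolds are simply connected. \qed

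\medskip

{\bf Proof of Corollary \ref{cor}.} The first assertion follows from the global version of Theorem \ref{main}. The second follows from it and from \cite[Theorem 1.1]{CL}, which states that a compact connected K\"ahler-Einstein surface with a holomorphic isometry into $\PP^N$ is homogeneous. \qed

\section{On foliations with Zariski dense leaves}

From now on $(Y,\F)$ is as in Theorem \ref{fol}, and $\dim Y=n+q$. The value $q=0$ is allowed. Fix an algebraic closure $K$ of $\C(Y)$. A {\em model} is a smooth projective variety $\hat Y$ with a generically finite morphism onto $Y$ and an embedding $\C(\hat Y)\subset K$ over $\C(Y)$. Any finite set of objects defined over $K$ becomes rational on some model.

We also write $\F\subset\Der(K)$ for the $K$-space defined by the foliation, and put $\N=\Der(K)/\F$. Its dual $\N^*\subset\Omega_K$ is the conormal space. For a subspace $\Psi\subset\Der(K)$ and a subfield $k\subset K$, put
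$$\rk(k|\Psi)=\dim\Psi-\dim\big(\Psi\cap\Der(K/k)\big).$$
This is the rank on $\Psi$ of the rational map given by $k$.

\subsection{Quotients and transversality}

A subspace of $\N$ is {\em flat} if it is stable under the Bott connection of $\F$. Equivalently, its annihilator in $\N^*$ is stable under Lie derivatives along $\F$. Sums and intersections of flat subspaces are flat.

\begin{lemma}\label{extend}
Every flat subspace of $\N$ extends to a subbundle of the normal bundle of $\F$ on a finite \'etale cover of $Y$. The natural maps between quotients of such subbundles have constant rank.
\end{lemma}

\begin{proof}
A flat subspace is a $K$-point of a Grassmann bundle of the normal bundle. Let $Y_1$ be its closure, which is generically finite over $Y$. Take a foliated chart $U_1\times U_2$ with plaques $U_1\times\{s\}$, and trivialize the normal bundle by the coordinates $s$. By flatness, $Y_1$ is locally invariant under translations in $U_1$. So the proper Zariski closed subset of $Y$ over which $Y_1\to Y$ fails to be finite and \'etale is a union of leaves. It is therefore empty, and the tautological bundle on $Y_1$ is the extension.

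The leaves in a connected finite \'etale cover are again Zariski dense. The locus where the rank of a parallel homomorphism drops is a union of leaves, so it is empty as well.
\end{proof}

\begin{definition}
A {\em quotient} of $\F$ is a subfield $k\subset K$ that is the field of constants of a subspace of $\F$. Write $T_k$ for the image of $\Der(K/k)$ in $\N$, and $\A_k=\N^*\cap K\Omega_k$ for the annihilator of $T_k$. An $n$-dimensional subspace $\Phi\subset\Der(K)$ is {\em admissible} if $\rk(k|\Phi)\leq\rk(k|\F)$ for every quotient $k$.
\end{definition}

Note that $K$ itself is a quotient, with $T_K=0$, and that
\begin{equation}\label{trdeg}
\mathrm{trdeg}\,k=\dim\A_k+\rk(k|\F).
\end{equation}
By Lemma \ref{descent}, $\A_k$ has a basis of forms $\beta\in\Omega_k$. For such a form, $d\beta$ vanishes on $\F\times\F$ and has zero contraction with $\Der(K/k)$. Hence $\G_k=\F+\Der(K/k)$ is involutive, and $T_k$ is flat.

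The next proposition says that a family of subvarieties that covers $Y$ and is transversal to an admissible $\Phi$ is also transversal to $\F$.

\begin{proposition}\label{trans}
Let $L\supset K$ be algebraically closed, let $L_0\subset L$ be a subfield, and let $G=\Der(L/L_0)$. Let $\Phi$ be admissible. If $\Phi$ and the restriction of $G$ to $K$ together span $L\otimes_K\Der(K)$, then the same is true with $\F$ in place of $\Phi$.
\end{proposition}

\begin{proof}
Let $\tilde\F\subset\Der(L)$ be the annihilator of $\N^*$. It is involutive and contains $\Der(L/K)$. Suppose that $G+\tilde\F\neq\Der(L)$. Let $L_1\supset L_0$ be the field of constants of $G\cap\tilde\F$, so that
$$G\cap\tilde\F\subset\Der(L/L_1)\subset G.$$
The field $k=K\cap L_1$ is a quotient. Indeed, it is the field of constants of the smallest subspace $\mathcal P\subset\F$ such that $L\otimes\mathcal P$ contains the restriction of $G\cap\tilde\F$ to $K$.

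Put $\tilde\G=\tilde\F+\Der(L/L_1)$. Its annihilator $L\N^*\cap L\Omega_{L_1}$ is stable under Lie derivatives along $G\cap\tilde\F$, so it has a basis in $\Omega_{L_1}$ by Lemma \ref{descent}. As for $\G_k$ above, it follows that $\tilde\G$ is involutive. It contains $\Der(L/K)$ and $\Der(L/L_1)$, hence $\Der(L/k)$ by Lemma \ref{chain}. Thus $\tilde\G=\tilde\F+\Der(L/k)$, which has codimension $\dim\A_k$.

Now $G\cap\tilde\G=\Der(L/L_1)$ vanishes on $k$, and $G+\tilde\G=G+\tilde\F\neq\Der(L)$. So the restriction of $G$ to $k$ has dimension at most
$$\dim G/(G\cap\tilde\G)=\dim(G+\tilde\G)/\tilde\G<\dim\A_k.$$
The restriction of $\Phi$ to $k$ has dimension at most $\rk(k|\F)$. By (\ref{trdeg}), the two together do not span the derivations from $k$ to $L$. This contradicts the hypothesis.
\end{proof}

\subsection{An auxiliary foliation}

By a {\em subquotient} of $\N$ we mean a quotient $E=\N''/\N'$ of flat subspaces. By Lemma \ref{extend}, it is a vector bundle on a finite \'etale cover of $Y$, and we pull it back to the models that dominate this cover.

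Let $k\subset K$ be algebraically closed. On a suitable model $\hat Y$, the field $k$ defines a morphism $\hat Y\to B$ with connected fibers, where $k$ is the algebraic closure of $\C(B)$. We call its general fibers the {\em $k$-fibers}. They are smooth and projective. An element of $E$ is {\em $k$-regular} if, on some model, it is holomorphic on the $k$-fibers. We say that $E$ is {\em $k$-trivial} if it has a basis that, on some model, is a holomorphic frame on the $k$-fibers. Both properties persist when the model or the field $k$ is enlarged.

\begin{lemma}\label{trivial}
Let $k$ be the intersection of a nonempty family of quotients $k_j$. Let $E$ be a subquotient of $\N$ which, for each $j$, is isomorphic as a vector bundle to a subquotient $\N''/\N'$ with $T_{k_j}\subset\N'$. Then $E$ is $k$-trivial.
\end{lemma}

\begin{proof}
The fields are algebraically closed and of finite transcendence degree, so we may assume that the family is finite. Choose a model $\hat Y$ on which all the bundles and the fibrations $\sigma_j:\hat Y\to B_j$ and $\sigma:\hat Y\to B$ of $k_j$ and $k$ are defined. Fix Hermitian metrics on $\hat Y$ and on the bundles.

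Fix $j$. The annihilators of $\N'$ and $\N''$ lie in $\A_{k_j}$, so they have bases in $\Omega_{k_j}$ by Lemma \ref{descent}. After enlarging $\hat Y$, we obtain a rational frame of $E^*$ represented by forms pulled back from $B_j$. Let $V\subset\hat Y$ be a dense Zariski open set on which these are holomorphic frames for all $j$, and on which every $\sigma_j$ is smooth with irreducible fibers. For $y,y'\in V$ with $\sigma_j(y)=\sigma_j(y')$, the $j$-th frame gives an isomorphism
$$\iota_j(y,y'):E_y\to E_{y'}$$
that depends rationally on $(y,y')$.

We claim that $\iota_j$ and its inverse are bounded. By Lemma \ref{extend}, $\G_{k_j}$ is a nonsingular foliation on a finite \'etale cover of $Y$, with conormal bundle $\A_{k_j}$. The fibers of $\sigma_j|_V$ map into its leaves. Conormal forms pulled back from $B_j$ are parallel along these fibers for the Bott connection of $\G_{k_j}$. So $\iota_j(y,y')$ is induced by parallel transport along any path from $y$ to $y'$ in the fiber. By compactness, the transport along a path of length $\ell$ and its inverse have norm at most $e^{C\ell}$. The claim now follows from Lemma \ref{paths}.

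Composing along chains of a fixed large length $d$, we get an isomorphism $E_{y_0}\to E_{y_d}$. It is rational on the variety of chains, and it is bounded together with its inverse. Let $B'\subset V$ be a general multisection of $\sigma$. By Lemma \ref{chain}, the chains that start in $B'$ contain an irreducible subvariety that maps dominantly and generically finitely to $\hat Y$ by the endpoint. A smooth compactification of this subvariety is a model, and its $k$-fibers lie in the fibers of $y_0$. Transport a rational frame of $E|_{B'}$ along the chains. On each $k$-fiber we obtain a rational frame of $E$ that is bounded and has a bounded dual frame. By Riemann's extension theorem, it is a holomorphic frame.
\end{proof}

\begin{proposition}\label{aux}
There are an admissible $\Phi$, a model $\hat Y$ on which $\Phi$ is defined, and a morphism $\pi:\hat Y\to B$ with connected fibers, with the following properties. The space $\Phi$ is tangent to the fibers of $\pi$. If $n+r$ is the dimension of the general fiber $Z$, then there is a rational relative $r$-form $\theta\neq0$ that is holomorphic on $Z$ and whose kernel is $\Phi$. In particular, $\Phi$ is involutive.
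\end{proposition}

\begin{proof}
{\bf Construction of $\Phi$:} We construct inductively a subspace $R\subset\N$ of dimension $s$ and functions $u_1,\dots,u_s\in K$. Write $\F+R$ for the preimage of $R$ in $\Der(K)$. We require that
\begin{itemize}
\item[(a)] $du_1,\dots,du_s$ are linearly independent on $\F+R$;
\item[(b)] every quotient $k$ contains at least $\dim(R+T_k)/T_k$ of the $u_i$.
\end{itemize}
Given such data, let $\Phi$ be the common kernel of the $du_i$ in $\F+R$. It has dimension $n$ by (a). It is admissible, since (a) and (b) give
$$\rk(k|\Phi)\leq\rk(k|\F+R)-\dim(R+T_k)/T_k=\rk(k|\F).$$

Start with $R=0$. At each stage, let $R_0$ be the largest flat subspace of $R$. Call $S\subset\N/R_0$ {\em simple} if it is a minimal nonzero flat subspace. For such an $S$, let $J(S)$ be the set of quotients $k$ with $S\not\subset(T_k+R_0)/R_0$, and put
$$k(S)=\bigcap_{k\in J(S)}k.$$
The set $J(S)$ contains $K$. For $k\in J(S)$, the space $S$ embeds in $\N/(T_k+R_0)$. By Lemmas \ref{extend} and \ref{trivial}, $S$ is $k(S)$-trivial.

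Suppose that there are a simple $S$ and a function $u\in k(S)$ with $du|_\Phi\neq0$. By the maximality of $R_0$, we have $S\not\subset R/R_0$. Choose a $k(S)$-regular element $\nu\in S$ outside $R/R_0$. Enlarge $R$ by a lift of $\nu$ and put $u_{s+1}=u$. Then (a) still holds. If $\dim(R+T_k)/T_k$ increases, then $k\in J(S)$, so $u\in k$. Thus (b) still holds too.

The process stops after at most $q$ steps. From now on $R,R_0,\Phi$ denote the final objects. Let $k_0$ be the field of constants of $\Phi$. Since the process has stopped,
\begin{equation}\label{stop}
k(S)\subset k_0\quad\text{for every simple } S\subset\N/R_0.
\end{equation}

\medskip

{\bf The bundle $\N/R$:} We first show that every factor $\N''/\N'$ of a composition series of $\N/R_0$ by flat subspaces is $k_0$-trivial. Choose a flat $T'\supset R_0$ that is minimal subject to $T'+\N'=\N''$. Every flat subspace that contains $R_0$ and is properly contained in $T'$ then lies in $\N'$. Let $S\subset T'/R_0$ be simple. For $k\in J(S)$, the space $T'\cap(T_k+R_0)$ is properly contained in $T'$, so it lies in $\N'$. Hence $\N''/\N'$ is a quotient of
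$$T'/\big(T'\cap(T_k+R_0)\big)\cong(T'+T_k)/(R_0+T_k).$$
By Lemmas \ref{extend} and \ref{trivial}, it is $k(S)$-trivial, and so it is $k_0$-trivial by (\ref{stop}).

Next let $\Sigma$ be the sum of the simple subspaces of $\N/R_0$. It is a direct sum of some of them, so it is $k_0$-trivial. The space $R/R_0$ is spanned by the images of the elements $\nu\in S$ chosen during the process. The image $S'$ of such an $S$ in $\N/R_0$ is zero or simple. If it is simple, then $J(S')\subset J(S)$, where $J(S)$ refers to the stage at which $S$ was chosen. Hence $k(S)\subset k(S')\subset k_0$. So $R/R_0$ is spanned by $k_0$-regular elements of $\Sigma$.

Let $\pi:\hat Y\to B$ be the fibration of $k_0$ on a model large enough for all these assertions. Holomorphic sections of a trivial bundle on the compact connected fiber $Z$ are constant. So $R/R_0$ is a constant subspace of the trivial bundle $\Sigma|_Z$. Using a composition series through $\Sigma$, we see that $\N/R$ extends to a quotient bundle $Q$ of $\N|_Z$ that is an iterated extension of trivial line bundles. All of this is defined over $\C(B)$.

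\medskip

{\bf The form $\theta$:} The space $\Phi$ is tangent to $Z$ by the definition of $k_0$. Since $u_i\in k_0$, the holomorphic bundle map $TZ\to Q$ has kernel $\Phi$ at a general point. Its $r$-th exterior power is a nonzero holomorphic section of $\Omega^r_Z\otimes\bigwedge^rQ$. The bundle $\bigwedge^rQ$ also has a filtration whose quotients are trivial line bundles. Take the smallest step of this filtration that contains the section, and project to its top quotient. The result is a nonzero holomorphic $r$-form $\theta$ on $Z$, which at a general point lies in the line $\bigwedge^r(TZ/\Phi)^*$. If $r=0$, take $\theta=1$. Holomorphic forms on $Z$ are closed, so $\Phi$ is involutive.
\end{proof}

\subsection{Behavior at infinity}

The following local lemma will allow us to apply Proposition \ref{trans} to limits of subvarieties.

\begin{lemma}\label{conic}
Let $X,X'$ be complex manifolds of dimension $n$, let $v_1,\dots,v_n$ be a holomorphic frame of $TX$, and let $P$ be holomorphic on $X\times X'$. Let $w=w(z,a,t)$ be a holomorphic map to $X'$, defined on a connected open subset of $X\times\C^{n-1}\times\C$ that meets $\{t=0\}$. Assume that for $t\neq0$ we have $P(z,w)\neq0$ and
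\begin{equation}\label{infty}
(v_1\log P,\dots,v_n\log P)(z,w)=t^{-e}(1,a),
\end{equation}
where $e\geq1$ is an integer. Then $(z,a)\mapsto w(z,a,0)$ has generic rank $n$.
\end{lemma}

\begin{proof}
Let $v^i$ be the dual frame. Write $a=(a_2,\dots,a_n)$ and put $\eta=v^1+\sum_{i\geq2} a_iv^i$. This is a contact form in the variables $(z,a)$. By (\ref{infty}), the form $d_z\log P$ pulls back to $\gamma=t^{-e}\eta$, and
$$d\gamma=t^{-e}\left(d\eta-e\frac{dt}{t}\wedge\eta\right).$$
The form in parentheses is nondegenerate on the bundle spanned by $t\partial_t$, $\partial_{z_i}$, $\partial_{a_i}$. Locally $P(z,w(z,a,t))$ is a power of $t$ times a unit, so its logarithmic differential $d\log P$ is a holomorphic section of the dual bundle. Define the vector field $V$ by $\iota_Vd\gamma=\gamma-d\log P$. Since $\iota_{t\partial_t}d\gamma=-e\gamma$, we have
\begin{equation}\label{V}
V=-\frac1e\,t\partial_t+t^eV_1,
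\end{equation}
where $V_1$ is holomorphic and tangent to $\{t=0\}$.

By (\ref{infty}), $(z,w)$ are local coordinates where $t\neq0$. In these coordinates,
$$d\gamma=\sum_{i,j}\frac{\partial^2\log P}{\partial w_j\partial z_i}\,dw_j\wedge dz_i,\qquad \gamma-d\log P=-d_w\log P.$$
The second form has no $dz$ component, so $V$ annihilates every function of $w$.

Suppose that the generic rank is less than $n$. Near a general point of $\{t=0\}$, there is then a holomorphic germ $g\not\equiv0$ on $X'$ with $g(w(z,a,0))\equiv0$. Write $g\circ w=t^bg_1$ with $b\geq1$ and $g_1|_{t=0}\not\equiv0$. By (\ref{V}),
$$0=V(g\circ w)=t^b\left(-\frac be\,g_1+O(t)\right),$$
which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{fol}}

Let $\overline Y\subset\PP^N$ be the complex conjugate variety, with the conjugate foliation $\overline\F$. For $z\in\overline Y$ and $w\in Y$, written in affine charts of $\PP^N$, put
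$$P(z,w)=\sum_{l=0}^Nz_lw_l.$$
We pull this rational function back to models and to their conjugates. Let $\Psi,\Psi'\subset\Der(K)$ have dimension $n$. Choose a basis $v_i$ of $\overline\Psi$ acting on $z$ and a basis $v'_j$ of $\Psi'$ acting on $w$. We call the pair $(\Psi,\Psi')$ {\em nondegenerate} if $\det(v_j'v_i\log P)\not\equiv0$. This notion is symmetric, because $P(\bar w,\bar z)=\overline{P(z,w)}$. We must show that the determinant for the pair $(\F,\F)$, computed in local holomorphic frames, is not locally bounded.

Let $\Phi$, $\pi:\hat Y\to B$ and $\theta$ be given by Proposition \ref{aux}. Note that $\dim B=q-r$.

\medskip

{\bf Step I: The pair $(\F,\Phi)$ is nondegenerate.} At a point $(\bar x,x)$, the mixed Hessian of $\log P$ is the Fubini-Study metric. It is positive definite on $\Phi$ at a general $x\in\hat Y$. So $(\Phi,\Phi)$ is nondegenerate. Let $v_i$ be a basis of $\overline\Phi$. For general $z$, the general level sets of $w\mapsto(v_i\log P(z,w))_{i}$ then have dimension $q$ and are generically transversal to $\Phi$.

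Apply Proposition \ref{trans}, where $L$ is the algebraic closure of the function field of $\overline{\hat Y}\times\hat Y$ and $L_0$ is generated by the functions of $z$ and the $v_i\log P$. It shows that these level sets are generically transversal to $\F$. So $(\Phi,\F)$ is nondegenerate, and by symmetry so is $(\F,\Phi)$.

\medskip

{\bf Step II: A limit of level sets that is transversal to $\Phi$.} Now let $v_1,\dots,v_n$ be a rational frame of $\overline\F$ on $\overline Y$, and put $\alpha_i=v_i\log P$. Choose a smooth projective birational modification $\Gamma$ of $\overline Y\times\hat Y$ on which
$$\rho:\Gamma\to\overline Y\times\PP^n\times B,\qquad(z,w)\mapsto\big(z,[1:\alpha_1:\cdots:\alpha_n],\pi(w)\big)$$
is a morphism. By Step I, $\rho$ is surjective. Its general fiber is an $r$-dimensional cycle that maps into a fiber $Z_b$ of $\pi$ and is generically transversal to $\Phi$. So the closed semipositive form
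$$\Theta_b=(\sqrt{-1})^{r^2}\,\theta\wedge\bar\theta\,|_{Z_b}$$
has positive integral over it.

Let $H\subset\PP^n$ be the hyperplane at infinity. Since $\Gamma$ is irreducible, the fibers of $\rho$ have dimension $r$ outside a subset of the target of codimension at least two. Let $(z,a,b)$ be a general point of the divisor $\overline Y\times H\times B$. The fiber over this point, counted with multiplicities, is a limit of general fibers over $\{z\}\times\PP^n\times\{b\}$, so it is homologous to them in $Z_b$. By Stokes' theorem, $\Theta_b$ has positive integral over it. Thus $\theta$ does not vanish identically on one of its components.

Consequently there is a prime divisor $D\subset\Gamma$ that dominates $\overline Y\times H\times B$, such that $\theta$ does not vanish identically on the general fibers of $\rho|_D$. It follows that the general fibers of
\begin{equation}\label{family}
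D\to\overline Y\times H
\end{equation}
have dimension $q$ and map to $\hat Y$ transversally to $\Phi$ at their general points. Here $\Phi$ is a nonsingular foliation near the image of a general point of $D$, because $\pi$ is smooth and $\theta\neq0$ there.

\medskip

{\bf Step III: The divisor $D$ dominates $\hat Y$.} Near a general point of $D$, put $a=(\alpha_2/\alpha_1,\dots,\alpha_n/\alpha_1)$, and write $1/\alpha_1=t^e$, where $t$ is a local equation of $D$ and $e\geq1$. Let $s=(s_1,\dots,s_q)$ be independent local first integrals of $\Phi$. By Step II, $(z,a,t,s)$ are local coordinates on $\Gamma$.

Fix $s$ and restrict $z$ to a plaque $X$ of $\overline\F$. The projection $\Gamma\to\hat Y$ then gives a map $w(z,a,t)$ to a plaque $X'$ of $\Phi$, and this map satisfies (\ref{infty}). By Lemma \ref{conic}, its restriction to $\{t=0\}$ has generic rank $n$. Letting $s$ vary, we see that $D\to\hat Y$ has generic rank $n+q$.

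\medskip

{\bf Step IV: Conclusion.} By Step III, $K$ embeds in the algebraic closure $L$ of $\C(D)$. Apply Proposition \ref{trans} with $L_0=\C(\overline Y\times H)$. It shows that the general fibers of (\ref{family}) are generically transversal to $\F$ as well. Let $s'$ be independent local first integrals of $\F$ on $Y$. Then $(z,a,t,s')$ are local coordinates on $\Gamma$ near a general point of $D$.

Fix $z$ and $s'$. We get a map $w(a,t)$ to a plaque of $\F$, holomorphic across $\{t=0\}$, with $\alpha(z,w(a,t))=t^{-e}(1,a)$. Let $w_1,\dots,w_n$ be coordinates on the plaque. Taking Jacobians gives
$$\det\left(\frac{\partial}{\partial w_j}\,v_i\log P\right)(z,w(a,t))\cdot\det\frac{\partial w}{\partial(t,a)}=-e\,t^{-ne-1}.$$
The second factor on the left is holomorphic. So the first is unbounded as $t\to0$. Since the $v_i$ form a frame of $\overline\F$ at $z$, the first factor is a nonzero constant multiple of (\ref{hess}) for this plaque and the leaf through $\bar z$. This proves Theorem \ref{fol}, and with it Theorem \ref{main}. \qed

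\begin{thebibliography}{99}

\bibitem[ALL]{ALL} Arezzo, C., Li, C. and Loi, A.: {\em Gromov-Hausdorff limits and holomorphic isometries}, preprint (2023).

\bibitem[Ax]{Ax} Ax, J.: {\em On Schanuel's conjectures}, Ann. of Math. (2) 93 (1971), 252-268.

\bibitem[CL]{CL} Caib\u{a}r, M. and Loi, A.: {\em Projectively induced K\"ahler-Einstein surfaces}, arXiv:2609.22832.

\bibitem[C]{C} Calabi, E.: {\em Isometric imbedding of complex manifolds}, Ann. of Math. (2) 58 (1953), 1-23.

\bibitem[Ca]{Ca} Campana, F.: {\em Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact}, Invent. Math. 63 (1981), 187-223.

\bibitem[Ch]{Ch} Chern, S. S.: {\em Einstein hypersurfaces in a K\"ahlerian manifold of constant holomorphic curvature}, J. Differential Geom. 1 (1967), 21-31.

\bibitem[D]{D} D'Angelo, J. P.: Several complex variables and the geometry of real hypersurfaces, CRC Press, Boca Raton, FL, 1993.

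\bibitem[Hu]{Hu} Huang: {\em Generalized Einstein Laurent polynomials, toric K\"ahler-Einstein rigidity, and finite exponential families}, arXiv:2609.18067.

\bibitem[H1]{H1} Hulin, D.: {\em Sous-vari\'et\'es complexes d'Einstein de l'espace projectif}, Bull. Soc. Math. France 124 (1996), 277-298.

\bibitem[H2]{H2} Hulin, D.: {\em K\"ahler-Einstein metrics and projective embeddings}, J. Geom. Anal. 10 (2000), 525-528.

\bibitem[K]{K} Koll\'ar, J.: Rational curves on algebraic varieties, Ergeb. Math. Grenzgeb. (3) 32, Springer, Berlin, 1996.

\bibitem[LZ]{LZ} Loi, A. and Zedda, M.: K\"ahler immersions of K\"ahler manifolds into complex space forms, Lecture Notes of the Unione Matematica Italiana 23, Springer, Cham, 2018.

\bibitem[Sa]{Sa} Salis, F.: {\em A local symmetry forces positivity for projectively induced K\"ahler-Einstein metrics}, arXiv:2611.27345.

\bibitem[Se]{Se} Seidenberg, A.: {\em Differential ideals in rings of finitely generated type}, Amer. J. Math. 89 (1967), 22-42.

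\bibitem[Sm]{Sm} Smyth, B.: {\em Differential geometry of complex hypersurfaces}, Ann. of Math. (2) 85 (1967), 246-266.

\bibitem[T3]{T3} {\em Projectively induced K\"ahler-Einstein threefolds}, preprint, arXiv:2612.40889.

\bibitem[Ts]{Ts} Tsukada, K.: {\em Einstein K\"ahler submanifolds with codimension 2 in a complex space form}, Math. Ann. 274 (1986), 503-516.

\bibitem[Um]{Um} Umehara, M.: {\em Einstein Kaehler submanifolds of a complex linear or hyperbolic space}, T\^ohoku Math. J. (2) 39 (1987), 385-389.

\bibitem[XY]{XY} Xiao, M. and Yuan, Y.: {\em Holomorphic maps from the complex unit ball to Type IV classical domains}, J. Math. Pures Appl. (9) 133 (2020), 139-166.

\bibitem[YC]{YC} Yomdin, Y. and Comte, G.: Tame geometry with application in smooth analysis, Lecture Notes in Math. 1834, Springer, Berlin, 2004.

\end{thebibliography}
\end{document}
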